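\documentclass[american]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{a4wide}
\usepackage{hyperref}

\newcommand{\defin}[1]{\textbf{#1}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\DD}{{\mathbb D}}
\newcommand{\uU}{{\mathcal U}}
\newcommand{\p}{\partial}
\newcommand{\abs}[1]{\lvert #1\rvert}
\renewcommand{\epsilon}{\varepsilon}

\theoremstyle{plain}
\newtheorem{main_theorem}{Theorem}
\renewcommand{\themain_theorem}{\Alph{main_theorem}}
\newtheorem*{corollaryIntro}{Corollary}
\newtheorem*{questionIntro}{Question}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Overtwistedness and $C^0$-stability in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

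\begin{abstract}
  We show that a contact structure on a closed manifold of dimension
  at least five is isotopic to any other one whose hyperplanes are
  sufficiently close and whose conformal symplectic structure differs
  by less than a dimensional constant.  This extends Colin's stability
  theorem from dimension three.  A local version certifies
  overtwistedness by two pointwise inequalities in place of an exact
  normal form.

  In the appendices we show that the second hypothesis can be neither
  dropped nor replaced by an integral bound.  Every isotopy class of
  contact structures is $C^0$-dense in its homotopy class of
  hyperplane fields, and every contact form is a $W^{1,p}$-limit of
  overtwisted ones for all $p<\infty$.
\end{abstract}

\maketitle

Overtwisted contact structures are classified by homotopy theory.
Eliashberg proved this in dimension~$3$ \cite{Eliashberg}, and
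Borman--Eliashberg--Murphy proved it in general \cite{BEM}.  To
recognize that a given structure in higher dimensions is overtwisted,
one can use the criteria of Casals--Murphy--Presas \cite{CMP} or the
overtwisted convex disk of Chiang--Niederkrüger \cite{CN}.  Each of
these asks for a model that matches the contact structure exactly.
How large an error can be tolerated?  More generally, which data of a
contact structure determine its isotopy class in a stable way?

Gray's theorem tolerates errors that are small in $C^1$.  In
dimension~$3$, Colin \cite{Colin} proved that $C^0$-small errors are
harmless as well; see also \cite[Section~4]{Vogel}.  His argument
relies on convex surfaces and on the uniqueness of tight structures on
the ball, and we know of no higher dimensional version in the
literature.  In this article we prove one.  We also show that the
literal generalization of Colin's statement is false.

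\medskip

Let $(M,\xi=\ker\alpha)$ be a contact manifold of dimension
$2n+1\ge5$, with Reeb field~$R$, and write $\omega=d\alpha$.  Choose a
compatible complex structure~$J$ on $\xi$, and measure everything in
the metric $\alpha^2+\omega(\cdot,J\cdot)$.  We say that a smooth
contact structure~$\xi'$ is \defin{$(\sigma,\epsilon)$-close} to $\xi$
if
\begin{itemize}
\item[(i)] $\xi'=\ker(\alpha+\gamma)$ with $\gamma(R)=0$ and
  $\abs{\gamma}\le\sigma$;
\item[(ii)] some positive multiple~$\alpha'$ of $\alpha+\gamma$
  satisfies
  $\abs{d\alpha'(v,w)-\omega(v,w)}\le\epsilon\,\abs v\,\abs w$ for all
  $v,w\in\xi'$.
\end{itemize}
Thus only the underlying almost contact structures are compared, that
is, the hyperplanes and their conformal symplectic classes.

\begin{main_theorem}\label{thm: stability}
  For every $n\ge2$ there is a constant $\epsilon_n>0$ with the
  following property.  Let $K\subset M$ be compact, let $O$ be an open
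  neighborhood of $K$, and let $\rho>0$.  Then there is a $\sigma>0$
  such that for every contact structure~$\xi'$ on $O$ that is
  $(\sigma,\epsilon_n)$-close to $\xi$, the inclusion of a
  neighborhood of $K$ is isotopic to an embedding~$\phi$ with
  $\phi^*\xi'=\xi$.  The isotopy stays in $O$ and moves no point by
  more than $\rho$.

  In particular, if $M$ is closed, then every contact structure that
  is $(\sigma,\epsilon_n)$-close to $\xi$ is isotopic to $\xi$.
\end{main_theorem}

\begin{remark*}
  \begin{itemize}
  \item[(a)] In dimension~$3$, condition~(ii) only says that $\xi$ and
    $\xi'$ induce the same orientation, and the statement for closed
    manifolds is Colin's theorem.  Our proof needs $n\ge2$.
  \item[(b)] Nothing is assumed about the function $\alpha'(R)$ or the
    form $\iota_Rd\alpha'$.  Both enter the contact condition for the
    linear interpolation between $\alpha$ and $\alpha'$, so the usual
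    Moser argument does not apply.
  \item[(c)] Almost contact data also govern the weak fillings of
    Massot--Niederkrüger--Wendl \cite{MNW}, and they are used in the
    approximation of confoliations by Gironella--Yu \cite{GY}.
    Theorem~\ref{thm: stability} shows that, near a contact structure,
    they determine the isotopy class.
  \end{itemize}
\end{remark*}

\begin{proof}[Proof of Theorem~\ref{thm: stability}]
  We regard $\xi'$ as a connection on the flow boxes of $R$.  In
  Section~\ref{sec: holonomy} we show that its holonomy is ordered by
  symplectic area.  In Section~\ref{sec: boxes} we deduce that, at
  every point and every small scale, there is a box in which $\xi'$
  resembles the standard structure.

  In Section~\ref{sec: gluing} the boxes of width $r_k=2^{-k}r_0$ are
  glued to contact forms $\alpha_0=\alpha,\alpha_1,\dotsc,\alpha_L$ on
  the interior of a compact neighborhood~$K_1$ of $K$.  Set
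  $\alpha_{L+1}=\alpha'$.  Proposition~\ref{prop: gluing} gives
  isotopies from $\ker\alpha_k$ to $\ker\alpha_{k+1}$ that move points
  by at most $2Dr_k$, where $D$ depends only on $n$.  The total
  displacement is less than $4Dr_0$.  We choose $r_0$ so that $10Dr_0$
  is less than $\rho$ and less than the distance from $K$ to
  $M\setminus K_1$.  The concatenation of these isotopies is then
  defined near $K$ and has the required properties.
\end{proof}

On a closed manifold, tightness and overtwistedness are therefore both
open conditions in the $C^0$-topology on almost contact structures.
For a local criterion, equip $\RR^3\times\RR^{2n-2}$ with the contact
form
\begin{equation*}
  \alpha_{\mathrm{OT}}=\cos\varrho\,dz+\varrho\sin\varrho\,d\vartheta
  -\sum_jt_j\,ds_j\;,
\end{equation*}
where $(\varrho,\vartheta,z)$ are cylindrical coordinates, and let
$\Sigma=\DD^2_{\le\pi}\times\{0\}\times[-S,S]^{2n-2}$.  By
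\cite[Theorem~A]{CN}, if $S$ is large enough, then every contact
manifold that contains $\Sigma$ with the singular distribution induced
by $\alpha_{\mathrm{OT}}$ is overtwisted.  Fix such an~$S$ and a
bounded open neighborhood~$O$ of $\Sigma$.  Theorem~\ref{thm:
  stability} with $K=\Sigma$ gives the following.

\begin{corollaryIntro}
  There is a $\sigma>0$ such that a contact manifold of dimension
  $2n+1$ is overtwisted whenever some embedding of $O$ pulls its
  contact structure back to one that is $(\sigma,\epsilon_n)$-close to
  $\ker\alpha_{\mathrm{OT}}$.
\end{corollaryIntro}

Without condition~(ii), nothing remains of these statements.

\begin{main_theorem}\label{thm: density}
  Let $\alpha$ be a contact form in dimension at least~$5$.  Let
  $\beta_t$ be a smooth path of nowhere vanishing $1$-forms with
  $\beta_0=\alpha$ that is constant outside a compact subset of an
  open set~$O$.  For every $\epsilon>0$ there is an isotopy~$\phi_t$
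  of the identity, compactly supported in $O$ and moving points by
  less than $\epsilon$, such that
  $\abs{\phi_1^*\alpha-\beta_1}<\epsilon$.
\end{main_theorem}

So if two contact structures on a closed manifold are homotopic as
cooriented hyperplane fields, each is a $C^0$-limit of structures
isotopic to the other.  On a ball, any two nowhere vanishing $1$-forms
are homotopic.  Cutting off such a homotopy, we see that the standard
$\RR^{2n+1}$ contains copies of $\Sigma$ on which its contact form is
arbitrarily close to $\alpha_{\mathrm{OT}}$.  A higher dimensional
Giroux criterion, as asked for in \cite{CN}, thus cannot be read off
from a uniform approximation of the induced $1$-form.

It does not help to require~(ii) only on average.

\begin{main_theorem}\label{thm: sobolev}
  Every contact form on a closed manifold of dimension at least~$5$ is
  the limit of a sequence of overtwisted contact forms, in $W^{1,p}$
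  for every $p<\infty$, and hence in every Hölder norm of exponent
  less than~$1$.
\end{main_theorem}

Our constant~$\epsilon_n$ comes from a compactness argument and is not
explicit.  We cannot decide the following.

\begin{questionIntro}
  Does Theorem~\ref{thm: stability} still hold if (ii) is replaced by
  the condition that $d\alpha'$ tames $J$, transported to $\xi'$ along
  $R$?
\end{questionIntro}

Several ingredients have classical models.  The monotonicity of
holonomy is taken from Eliashberg--Thurston \cite{ET}.  The rigidity
of the case $\epsilon=0$ goes back to Libermann's observation on
conformal factors; compare \cite{McDuff}.  Lemma~\ref{lemma:
  pentagons} is a relative of the isotropic fillings of Gromov
\cite{Gromov} and Allcock \cite{Allcock}.  Passing from one scale to
the next is the method of Reifenberg \cite{Reifenberg} and
Cheeger--Colding \cite[Appendix~1]{CC}.

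In Appendix~\ref{sec: density} we prove Theorem~\ref{thm: density} by
a version of Nash's twist \cite{Nash}, which D'Ambra \cite{DAmbra}
used for distributions in positive codimension.  In Appendix~\ref{sec:
  sobolev} we deduce Theorem~\ref{thm: sobolev}.

\section{A loop of positive area has negative holonomy}
\label{sec: holonomy}

Let $\omega_0$ be the standard symplectic form on $\RR^{2n}$ and let
$\lambda=\frac12\,\omega_0(x,dx)$.  The \defin{area} of a closed curve
is the integral of $\lambda$ along it.  An arc is
\defin{$\eta$-straight} if its unit tangent vector stays within
distance~$\eta$ of a fixed unit vector, its \emph{direction}.

Fix a compact neighborhood $K_1\subset O$ of $K$.  Around every
$p\in K_1$ choose coordinates $(x,z)\in\RR^{2n}\times\RR$, centered at
$p$, in which $\alpha=dz+\lambda$ and in which the metric is Euclidean
at $p$.  They can be obtained from finitely many Darboux charts by
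Heisenberg translations and a bounded set of linear symplectic maps,
so they have uniform size and uniform $C^2$-bounds.  Given $\eta>0$,
there is therefore a $\rho_0\le1$ such that the balls $B(p,\rho_0)$
are contractible, lie in $O$, and have the following properties for
$\sigma\le1/100$.
\begin{itemize}
\item[(C1)] The metric differs from the Euclidean one by a factor of
  at most $1.01$, and every $v\in\xi'$ satisfies
  $\abs v\le1.1\,\abs{dx(v)}$.
\item[(C2)] Let $(x',z')$ be the chart at another point of $K_1$ in
  the ball.  Then $\abs{dx'(v)}\le1.01\,\abs{dx(v)}$ for all tangent
  vectors~$v$.  A curve whose $x$-projection is a segment has an
  $\eta$-straight $x'$-projection.
\end{itemize}
The \defin{lift} of a curve in $\RR^{2n}$ is a curve tangent to $\xi'$
that projects onto it.  It is determined by its starting point.
Lifting maps $z$-lines to $z$-lines and preserves their order.  For a
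closed curve, this map is the \defin{holonomy}.

\medskip

The constants are chosen in the following order.  The letter~$C$
always denotes a constant that depends only on $n$, and not on any of
the following choices.  First we take $\delta\le10^{-5}$ small enough
for Section~\ref{sec: gluing}.  Then we fix an integer $N\ge2/\delta$
and set
\begin{equation*}
  D=10^7\sqrt N\;,\qquad m=10^5N\;,\qquad\kappa=1/(ND^2)\;.
\end{equation*}
Lemma~\ref{lemma: pentagons} below gives $\eta\le1/100$ from $m$ and
$\kappa$, and we put $\epsilon_n=10^{-6}\min(\delta,\eta)$.  Up to
here everything depends only on $n$.  Next comes $\rho_0$.  Then we
choose $r_0$ as in the proof of Theorem~\ref{thm: stability}, and so
that $Dr_0\le\eta\rho_0/(100m)$.  Finally $\sigma=\delta r_0/200$.
From now on $\xi'$ is $(\sigma,\epsilon_n)$-close to $\xi$.

\begin{proposition}\label{prop: holonomy}
  Let $r\le r_0$.  Let $c$ be a closed curve of length at most $Dr$
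  and area at least $r^2/N$, consisting of at most $m$ arcs that are
  $\eta$-straight.  Then every lift of $c$ that starts in
  $B(p,\rho_0/2)$ ends strictly below its starting point.
\end{proposition}

Call a closed curve~$c$ \defin{$\eta$-starlike} with center~$d$ if
$\omega_0(c-d,\dot c)\ge\eta\,\abs{c-d}\,\abs{\dot c}>0$ everywhere.
Square brackets denote polygonal paths.

\begin{proof}
  Let $a_j$ be the vertices of $c$ and $c_j$ its arcs.  Apply
  Lemma~\ref{lemma: pentagons} after translating $c$ and rescaling it
  by $1/(Dr)$.  We obtain $\eta$-starlike loops $P_1,\dotsc,P_m$ whose
  product is, up to backtracking,
  $[o,b_1,a_1]\cdot c\cdot[a_1,b_1,o]$.  By Lemma~\ref{lemma:
    starlike} the holonomy of each $P_j$ lowers every point.  Since
  lifting preserves order, so does the holonomy of $c$.  All paths
  that occur have total length at most $20m\,Dr/\eta\le\rho_0/5$, so
  their lifts stay in $B(p,\rho_0)$.
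\end{proof}

\begin{lemma}\label{lemma: pentagons}
  Let $n\ge2$, $m\ge2$ and $\kappa>0$.  Every sufficiently small
  $\eta>0$ has the following property.  Let $c$ be a closed curve in
  $\RR^{2n}$ through the origin, of length at most~$1$ and area at
  least~$\kappa$.  Suppose that it consists of $\eta$-straight
  arcs~$c_j$ from $a_j$ to $a_{j+1}$, with $j$ taken modulo $m$, some
  of which may be points.  Then there are points $o$, $b_j$, $d_j$ of
  norm at most $1/\eta$ such that each pentagon
  \begin{equation*}
    P_j=[o,b_j,a_j]\cdot c_j\cdot[a_{j+1},b_{j+1},o]
  \end{equation*}
  is $\eta$-starlike with center~$d_j$.
\end{lemma}

\begin{proof}
  Otherwise there is a sequence of counterexamples with $\eta\to0$.
  After passing to a subsequence, the vertices, lengths and directions
  of the arcs converge.  The limit is a closed polygon of area
  $A\ge\kappa$ with $a_{j+1}=a_j+\ell_je_j$.  A side may have length
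  $\ell_j=0$, but it still has a direction~$e_j$.

  It suffices to find $o,b_j,d_j$ for this polygon such that
  $\omega_0(y-d_j,v)>0$ on each of the five sides of $P_j$, where $y$
  is a point of the side and $v$ is its direction.  These strict
  inequalities persist, with a uniform margin, for all curves far out
  in the sequence, which is a contradiction.

  Choose $o$ outside the lines $a_j+\RR e_j$, and take it as the new
  origin.  With $t_j=\frac12\omega_0(b_j,a_j)$, the area of $P_j$ is
  \begin{equation*}
    \tfrac12\,\omega_0(a_j,a_{j+1})+t_j-t_{j+1}\;.
  \end{equation*}
  The first terms add up to $A$, so we can prescribe the $t_j$ in such
  a way that every pentagon has area $A/m$.  After adding a constant,
  no $t_j$ is zero.  Then $b_j$ is free to move in an affine
  hyperplane that misses the origin, and such a hyperplane lies in no
  proper linear subspace.  Since $2n\ge4$, a generic choice makes
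  $a_j,e_j,b_j,b_{j+1}$ linearly independent for every~$j$.

  The sides of $P_j$ have the directions
  \begin{equation*}
    v_1=b_j\;,\quad v_2=a_j-b_j\;,\quad v_3=e_j\;,\quad
    v_4=b_{j+1}-a_{j+1}\;,\quad v_5=-b_{j+1}\;.
  \end{equation*}
  Let $f_i(d)=\omega_0(y-d,v_i)$, where $y$ is any point of the $i$-th
  side.  The vectors $v_1,\dotsc,v_4$ are independent, so there is a
  $d_j$ at which $f_1,\dotsc,f_4$ all take a given small value $s>0$.
  Since $f_1+f_2+\ell_jf_3+f_4+f_5=2A/m$, we also have $f_5(d_j)>0$.
\end{proof}

\begin{lemma}\label{lemma: starlike}
  The lift of an $\eta$-starlike curve ends strictly below its
  starting point.
\end{lemma}

\begin{proof}
  Let $q$ be the starting point.  Lift the segment from $c(0)$ to the
  center~$d$, beginning at $q$.  From its endpoint, lift all segments
  $t\mapsto d+t\,(c(s)-d)$.  This gives a map $F(t,s)$ for which
  $F(1,\cdot)$ is a closed curve through $q$ lying over $c$.

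  Since $\p_tF$ is tangent to $\xi'$, we have $F^*\alpha'=g\,ds$, with
  $g(0,s)=0$ and $\p_tg=d\alpha'(\p_tF,\p_sF)$.  Write
  $\p_sF=w+g\,R/\alpha'(R)$ with $w\in\xi'$.  Then
  \begin{equation*}
    \p_tg=d\alpha'(\p_tF,w)+k\,g
  \end{equation*}
  for some function~$k$.  The vectors $\p_tF$ and $w$ project to $c-d$
  and $t\dot c$.  By (ii), (C1) and $2\epsilon_n<\eta$, the first term
  is positive for $t>0$.  Hence $g(1,s)>0$.  The closed curve
  $F(1,\cdot)$ thus crosses every lift of $c$ upwards, and the lift
  that starts at $q$ stays strictly below it.
\end{proof}

\section{Flat boxes exist at every scale}
\label{sec: boxes}

Write $Q(s)=\{(x,\zeta)\mid\abs x\le s,\ \abs\zeta\le s^2\}$.

\begin{definition}
  A \defin{box of width~$r$} at $p\in K_1$ is a compact set
  $U\subset B(p,Dr)$ together with a smooth function~$\zeta$, such
  that $\zeta(p)=0$, $d\zeta(R)>0$, and $(x,\zeta)$ maps $U$
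  diffeomorphically onto $Q(1000r)$.  We denote the preimage of
  $Q(sr)$ by $U(s)$, and we set
  \begin{equation*}
    \theta=d\zeta+\lambda\;,\qquad\text{so that}\qquad
    d\theta=\omega\quad\text{and}\quad\theta(R)>0\;.
  \end{equation*}
  The box is \defin{flat} if the following holds for every curve of
  length at most $100r$ that consists of at most five $\eta$-straight
  arcs: each lift that starts in $U(100)$ stays in $U$ and satisfies
  $\bigl|\int\theta\bigr|\le\delta r^2$.
\end{definition}

The function~$\zeta$ may be very different from $z$.  In particular,
the true height of a box need not be comparable to $r^2$.

\begin{proposition}\label{prop: boxes}
  There is a flat box of every width $r\le r_0$ at every point of
  $K_1$.
\end{proposition}

\begin{proof}
  Let $\tau$ be the boundary of a square in a complex line, based at
  the corner~$0$ and oriented so that its area is $-r^2/N$.  Let $h$
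  be its holonomy, acting on the $z$-axis.  Proposition~\ref{prop:
    holonomy}, applied to $\tau^{-1}$, shows that $h(z)>z$.  On the
  interval between the points $h^{\pm10^6N}(0)$ we can therefore
  choose a smooth function~$\zeta$ with positive derivative such that
  \begin{equation*}
    \zeta(0)=0\qquad\text{and}\qquad\zeta\circ h=\zeta+r^2/N\;.
  \end{equation*}
  Extend $\zeta$ over $\abs x\le1000r$ by making it constant along the
  lifts of the rays from the origin.  The ends of the interval are
  reached by lifting curves of length $4\cdot10^6\sqrt N\,r$, so the
  resulting set~$U$ lies in $B(p,Dr)$.  It is a box of width~$r$.

  Let $c$ be a curve as in the definition of flatness, and put
  $A=\int_c\lambda$.  Then $\abs A\le10^4r^2$.  Close $c$ up by two
  radial segments to a loop~$\hat c$ based at $0$.  This loop has
  area~$A$, because $\lambda$ vanishes on rays.  Denote its holonomy
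  by $H$, and let $j$ be the integer with
  \begin{equation*}
    j\,r^2/N\le-A<(j+1)\,r^2/N\;.
  \end{equation*}
  The loops $\hat c\cdot\tau^{-(j+2)}$ and
  $\tau^{j-1}\cdot\hat c^{-1}$ both have area at least $r^2/N$.  They
  have length at most $Dr$ and consist of at most $m$ arcs.
  Proposition~\ref{prop: holonomy} gives
  \begin{equation*}
    h^{j-1}(z)<H(z)<h^{j+2}(z)\;.
  \end{equation*}
  The change $\Delta\zeta$ along the lift of $c$ thus lies between
  $(j-1)\,r^2/N$ and $(j+2)\,r^2/N$.  Hence
  \begin{equation*}
    \Bigl|\int\theta\Bigr|=\abs{\Delta\zeta+A}\le2r^2/N\le\delta r^2\;.
  \end{equation*}
  The same argument, applied to the initial pieces of $c$, shows that
  the lift stays in $U$.
\end{proof}

At the largest and at the smallest scale we use special boxes.

\begin{lemma}\label{lemma: ends}
  \begin{itemize}
  \item[(a)] The box of width~$r_0$ with $\zeta=z$, and thus
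    $\theta=\alpha$, is flat.
  \item[(b)] If $r$ is small enough, depending on $\xi'$, then at
    every point of $K_1$ there is a flat box of width~$r$ on which
    \begin{equation*}
      \abs{(\theta-\alpha')(X)}\le\delta r^2/100\qquad\text{and}\qquad
      \abs{(d\alpha'-\omega)(X,Y)}\le\delta r^2/100
    \end{equation*}
    for all vectors $X,Y$ on which $\abs{dx}\le r$ and
    $\abs{\alpha'}\le r^2$.
  \end{itemize}
\end{lemma}

\begin{proof}
  (a) Along a lift we have $\alpha=-\gamma$, so
  $\abs{\int\alpha}\le110\,\sigma r_0\le\delta r_0^2$.  This estimate
  also keeps the lift inside the box.

  (b) Write $y=(x,z)$ and $\zeta(y)=\int_0^1\alpha'_{ty}(y)\,dt$.
  Since $\lambda$ vanishes on rays, the homotopy formula of the
  Poincaré lemma gives
  \begin{equation}\label{eq: poincare}
    (\alpha'-\theta)_y(X)=\int_0^1t\,(d\alpha'-\omega)_{ty}(y,X)\,dt\;.
  \end{equation}
  At $p$ we have $d\zeta=\alpha'$.  For small $r$, uniformly in $p$,
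  the function~$\zeta$ thus defines a box of width~$r$.

  In the following, the constants in $O(\cdot)$ may depend on $\xi'$.
  On the box, $y$ and $X$ have length $O(r)$, and both
  $\alpha'_{ty}(y)$ and $\alpha'_{ty}(X)$ are $O(r^2)$.  Decompose
  $d\alpha'-\omega=e+\alpha'\wedge\nu$ with $\iota_Re=0$.  By (ii) and
  (C1) we have
  $\abs{e(v,w)}\le2\epsilon_n\abs{dx(v)}\,\abs{dx(w)}$ for all
  vectors.  Therefore \eqref{eq: poincare} is bounded by
  $1000\,\epsilon_nr^2+O(r^3)$, and $(d\alpha'-\omega)(X,Y)$ is
  bounded by $2\epsilon_nr^2+O(r^3)$.  This proves both inequalities.
  Integrating the first one along a lift shows that the box is flat.
\end{proof}

We next compare overlapping boxes.  Let $q_0,q\in U(100)$ be points in
a flat box, with horizontal coordinates $x_0$ and $x$.  Suppose that
\begin{equation*}
  \bigl|\zeta(q)-\zeta(q_0)+\tfrac12\omega_0(x_0,x)\bigr|+\delta r^2
  \le s^2r^2\qquad\text{and}\qquad\abs{x-x_0}+4sr\le100r\;.
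\end{equation*}
Starting at $q_0$, lift the segment $[x_0,x]$ followed by a square of
signed area $a\in[-s^2r^2,s^2r^2]$.  The endpoint lies over $x$ and
depends continuously on $a$.  Its $\zeta$-coordinate is within
$\delta r^2$ of $\zeta(q_0)-\frac12\omega_0(x_0,x)-a$.  By the
intermediate value theorem,
\begin{equation}\label{eq: joining}
  \text{$q_0$ is joined to $q$ by the lift of five segments of total
    length at most $\abs{x-x_0}+4sr$.}
\end{equation}

\begin{lemma}\label{lemma: overlap}
  Let $U$ and $U'$ be flat boxes whose widths $r$ and $r'$ differ by a
  factor of at most~$2$, and suppose that $U(3)$ meets $U'(3)$.  Then
  $U(3)\subset U'(100)$, and on $U(3)\cap U'(3)$ there is a function
  $u$ with $du=\theta-\theta'$ and $\abs u\le5\delta r^2$.  If both
  boxes are as in Lemma~\ref{lemma: ends}(a), then $u=0$.
\end{lemma}

\begin{proof}
  Both boxes lie in the contractible ball $B(p,\rho_0)$.  There the
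  closed form $\lambda-\lambda'$ has a primitive~$f$.  Put
  $u=\zeta-\zeta'+f$ on $U\cap U'$, and normalize $f$ so that $u$
  vanishes at a point $q_0\in U(3)\cap U'(3)$.  In the case of
  Lemma~\ref{lemma: ends}(a), the function~$u$ extends to the whole
  ball with $du=0$, so it vanishes.

  Let $q\in U(3)$.  By \eqref{eq: joining} with $s=5$, it is joined to
  $q_0$ by the lift of five segments of total length at most $26r$.
  By (C2), the $x'$-projection of this path consists of five
  $\eta$-straight arcs of total length at most $54r'$.  Flatness of
  $U'$ shows that the path stays in $U'$, with
  $\abs{x'(q)}\le57r'$ and $\abs{\zeta'(q)}\le1600\,r'^2$.  Thus
  $q\in U'(100)$.  Finally $u(q)$ is the integral of $\theta-\theta'$
  along the path, which is at most $\delta r^2+\delta r'^2$ in
  absolute value.
\end{proof}

\begin{lemma}\label{lemma: cover}
  Suppose that a flat box of width~$r$ has been chosen at every point
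  of $K_1$.  There are finitely many of them such that the sets
  $U_i(1)$ cover $K_1$, and no point lies in more than $C$ of the sets
  $U_i(3)$.
\end{lemma}

\begin{proof}
  Choose centers $p_1,p_2,\dotsc\in K_1$ successively, each outside
  the sets $U_i(1)$ of its predecessors.  We claim that for every flat
  box~$U$ of width~$r$, at most $C$ centers lie in $U(100)$.

  If not, the pigeonhole principle gives $i<j$ such that the
  $x$-coordinates of $p_i$ and $p_j$ differ by at most $10^{-5}r$ and
  their $\zeta$-coordinates by at most $10^{-5}r^2$.  By \eqref{eq:
    joining} they are joined by the lift of five segments of total
  length at most $r/10$.  Then (C2) and the flatness of $U_i$ give
  $p_j\in U_i(1)$, a contradiction.

  By the claim the centers have no accumulation point, so the process
  stops and yields a covering.  If several sets $U_i(3)$ have a common
  point, then by Lemma~\ref{lemma: overlap} their centers all lie in
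  one set $U_{i_0}(100)$.  The claim bounds their number.
\end{proof}

\section{Contact forms from coverings by boxes}
\label{sec: gluing}

Let $r_k=2^{-k}r_0$, and take $L\ge1$ so large that Lemma~\ref{lemma:
  ends}(b) applies to $r_L$.  For $0\le k\le L$, let $\uU_k$ be a
family of flat boxes of width~$r_k$ as in Lemma~\ref{lemma: cover}.
For $k=0$ and $k=L$ we use the boxes from parts (a) and (b) of
Lemma~\ref{lemma: ends}.

Denote the interior of $U_i(3)$ by $V_i$.  For boxes of equal or
consecutive widths with $V_i\cap V_j\ne\emptyset$, we fix once and for
all functions $u_{ij}=-u_{ji}$ as in Lemma~\ref{lemma: overlap}, with
$u_{ii}=0$.  Since $du_{ij}=\theta_i-\theta_j$, the functions
\begin{equation*}
  c_{ijl}=u_{ij}+u_{jl}+u_{li}
\end{equation*}
are locally constant.

\begin{proposition}\label{prop: gluing}
  If $\delta$ is small enough, depending only on $n$, there are
  contact forms $\alpha_0=\alpha,\alpha_1,\dotsc,\alpha_L$ on the
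  interior of $K_1$ with the following property.  Set
  $\alpha_{L+1}=\alpha'$.  For every $k\le L$ there is an isotopy that
  carries $\ker\alpha_k$ to $\ker\alpha_{k+1}$, moves points by at
  most $2Dr_k$, and is defined on all points at distance more than
  $2Dr_k$ from $M\setminus K_1$.
\end{proposition}

We use Gray's argument in the following form.  Let $\Theta$ be a
$1$-form on an open subset of $M\times[0,1]$ that restricts to a
contact form on every slice.  There is a unique vector field~$Z$ with
\begin{equation}\label{eq: gray}
  dt(Z)=1\;,\qquad\Theta(Z)=0\;,\qquad
  d\Theta(Z,\cdot)=0\ \text{ on }\ker\Theta\;.
\end{equation}
Its flow maps slices to slices and preserves $\ker\Theta$.  It
therefore identifies the contact structures on the slices.

\begin{proof}
  Fix $k<L$ and write $r=r_k$.  The indices $i,j,l$ will run through
  $\uU_k\cup\uU_{k+1}$, and $s_i\in\{r,r/2\}$ denotes the width of
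  $U_i$.  We work over the interior of $K_1$ times $[0,1]$, and $d$ is
  the differential on this product.  Give the boxes in $\uU_k$ the
  weight $w_i=1-t$, and those in $\uU_{k+1}$ the weight $w_i=t$.

  \smallskip
  \emph{The partition of unity.}  The functions~$\zeta_i$ are close to
  each other, up to transition terms, but their derivatives are not.
  We will correct them and choose the partition of unity at the same
  time.  Let $b\ge0$ be a smooth function that equals $1$ on $Q(3/2)$
  and has support in $Q(2)$.  At a point~$q$, introduce an unknown
  number $v_i\in[-s_i^2,s_i^2]$ for every $i$ with $q\in V_i$, and put
  \begin{equation*}
    b_i=w_i\;b\Bigl(\frac{x_i}{s_i},\frac{\zeta_i+v_i}{s_i^2}\Bigr)\;,
    \qquad\chi_i=\frac{b_i}{\sum_lb_l}\;.
  \end{equation*}
  Whatever the $v_i$ are, $b_i$ equals $w_i$ on $U_i(1)$ and vanishes
  outside $U_i(5/2)$.  In particular $\sum_lb_l\ge1$.  Consider the
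  system
  \begin{equation}\label{eq: fixed point}
    v_i=-\sum_l\chi_l\,u_{il}\;.
  \end{equation}
  There are at most $C$ unknowns.  The right hand side is bounded by
  $C\delta r^2$, and its Lipschitz constant in $v$ is at most
  $C\delta$.  For small $\delta$ there is thus a unique solution.

  An index~$l$ with $q\notin V_l$ contributes nothing near $q$.  The
  implicit function theorem therefore shows that $v_i$ is smooth on
  $V_i\times[0,1]$, and that the $\chi_i$ form a smooth partition of
  unity.

  \smallskip
  \emph{The corrected forms.}  Put $\tilde\theta_i=\theta_i+dv_i$, so
  that $d\tilde\theta_i=\omega$.  Equation~\eqref{eq: fixed point}
  gives
  \begin{align}
    \tilde\theta_i&=\sum_l\chi_l\,\theta_l-\sum_lu_{il}\,d\chi_l\;,
    \label{eq: average}\\
    \tilde\theta_i-\tilde\theta_j&=\sum_lc_{ijl}\,d\chi_l\;.
    \label{eq: difference}
  \end{align}
  Fix a point and an index~$j$ such that the point lies over $V_j$.
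  The $\chi_l$ are functions of $t$, of the $x_i$ and of the
  $\zeta_i+v_i$, and $d(\zeta_i+v_i)=\tilde\theta_i-\lambda_i$.
  Together with (C2) this shows that every tangent vector~$X$
  satisfies
  \begin{equation}\label{eq: dchi}
    \abs{d\chi_l(X)}\le C\,\Bigl(\abs{dt(X)}+\frac{\abs{dx_j(X)}}r
    +\max_i\frac{\abs{\tilde\theta_i(X)}}{r^2}\Bigr)\;.
  \end{equation}

  Take $X=R$ and let $a=\sum_l\chi_l\,\theta_l(R)>0$.  Then
  \eqref{eq: average} and \eqref{eq: dchi} give
  \begin{equation*}
    \max_i\abs{\tilde\theta_i(R)-a}\le C\delta\,
    \max_i\abs{\tilde\theta_i(R)}\;.
  \end{equation*}
  Hence $\tilde\theta_j(R)>0$.  It follows that $dt$,
  $\tilde\theta_j/r^2$ and the components of $dx_j/r$ form a coframe.
  Let $\|\cdot\|$ be the norm in which it is orthonormal.  By
  \eqref{eq: difference} and \eqref{eq: dchi}, the number
  $\mu=\max_l\|d\chi_l\|$ satisfies $\mu\le C\,(1+\delta\mu)$.  Thus
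  $\mu\le C$.

  \smallskip
  \emph{The isotopy.}  Define $\Theta=\sum_i\chi_i\,\tilde\theta_i$.
  By \eqref{eq: difference},
  \begin{equation*}
    \Theta=\tilde\theta_j+\sum_{i,l}c_{ijl}\,\chi_i\,d\chi_l
    \qquad\text{and}\qquad
    d\Theta=\omega+\sum_{i,l}c_{ijl}\,d\chi_i\wedge d\chi_l\;,
  \end{equation*}
  so that
  \begin{equation}\label{eq: close to model}
    \|\Theta-\tilde\theta_j\|\le C\delta r^2\qquad\text{and}\qquad
    \|d\Theta-\omega\|\le C\delta r^2\;.
  \end{equation}
  In our coframe, $\tilde\theta_j/r^2$ is one of the basis covectors
  and $\omega/r^2$ is the standard form on the $dx_j/r$.  For small
  $\delta$, the form~$\Theta$ is therefore contact on every slice.
  Moreover, the solution of the linear equations~\eqref{eq: gray}
  satisfies
  \begin{equation*}
    \abs{dx_j(Z)}\le C\delta r\qquad\text{and}\qquad
    \abs{\tilde\theta_j(Z)}\le C\delta r^2\;.
  \end{equation*}
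  Along a trajectory, $x_j$ thus changes by at most $C\delta r$ and
  $\zeta_j+v_j$ by at most $C\delta r^2$.  Since
  $\abs{v_j}\le C\delta r^2$, a trajectory that starts in $U_j(1)$
  cannot leave $U_j(2)$.  This set has diameter at most $2Dr$, which
  gives the statements about the domain and the displacement.

  The restriction of $\Theta$ to $t=0$ is built from $\uU_k$ alone,
  and we call it $\alpha_k$.  Its restriction to $t=1$ is built in the
  same way from $\uU_{k+1}$, so it is $\alpha_{k+1}$.  For $\uU_0$ all
  $u_{ij}$ vanish and all $\theta_i$ equal $\alpha$.  Hence
  $\alpha_0=\alpha$.

  \smallskip
  \emph{The last step.}  Let $r=r_L$, and make the construction above
  with $\uU_L$ alone and all weights equal to~$1$.  By \eqref{eq:
    average}, Lemma~\ref{lemma: ends}(b) and (C2),
  \begin{equation*}
    \|\tilde\theta_j-\alpha'\|\le\max_l\|\theta_l-\alpha'\|+C\delta r^2
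    \le C\delta\,\bigl(r^2+\|\alpha'\|\bigr)\;.
  \end{equation*}
  Since $\|\tilde\theta_j\|=r^2$, we obtain
  $\|\tilde\theta_j-\alpha'\|\le C\delta r^2$.  The second inequality
  in Lemma~\ref{lemma: ends}(b) now gives
  $\|d\alpha'-\omega\|\le C\delta r^2$.  Thus
  $\Theta=(1-t)\,\alpha_L+t\,\alpha'$ also satisfies \eqref{eq: close
    to model}, and the same argument yields the last isotopy.
\end{proof}

\appendix

\section{Every isotopy class is dense in its homotopy class}
\label{sec: density}

We first add a single term $a\,d\psi$ to a contact form.  In dimension
at least~$5$, Nash's twist can be carried out inside the level sets of
$\psi$, and so it becomes a diffeomorphism.

\begin{lemma}\label{lemma: twist}
  Let $\alpha$ be a contact form on an open ball~$B$ of dimension
  $2n+1\ge5$.  Let $\psi$ be a function such that $\alpha\wedge d\psi$
  vanishes nowhere, and let $a$ be a function with compact support.
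  Then there are compactly supported isotopies~$\phi_t$ with
  arbitrarily small displacement for which $\phi_1^*\alpha$ is
  arbitrarily $C^0$-close to $\alpha+a\,d\psi$.
\end{lemma}

\begin{proof}
  On the bundle $E=\ker\alpha\cap\ker d\psi$, the form $d\alpha$ has
  constant rank $2n-2\ge2$.  Since $B$ is contractible, there are
  sections $e_1,e_2$ of $E$ with $d\alpha(e_1,e_2)=1$.  Choose a
  compactly supported function~$\chi$ that equals $1$ on the support
  of $a$, and put
  \begin{equation*}
    X_\vartheta=\chi\cos\vartheta\;e_1+a\sin\vartheta\;e_2\;,
    \qquad\text{so that}\qquad
    d\alpha(X_\vartheta,\p_\vartheta X_\vartheta)=a\;.
  \end{equation*}
  Let $\Psi(s,\vartheta,y)$ be the time~$s$ flow of $X_\vartheta$, and
  let $w=\alpha(\p_\vartheta\Psi)$.  We have $\alpha(\p_s\Psi)=0$ and
  $\p_\vartheta\Psi=s\,\p_\vartheta X_\vartheta+O(s^2)$.  Therefore
  \begin{equation*}
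    \p_sw=d\alpha(\p_s\Psi,\p_\vartheta\Psi)=s\,a+O(s^2)\;,
    \qquad w=\tfrac12s^2a+O(s^3)\;,
  \end{equation*}
  uniformly in $\vartheta$ and $y$.

  Fix a small $s>0$ and consider the vector field
  $y\mapsto X_{2\psi(y)/s^2}(y)$.  Its length is bounded independently
  of $s$, and $\psi$ is constant along its trajectories.  Its time~$s$
  flow is thus $\phi(y)=\Psi\bigl(s,2\psi(y)/s^2,y\bigr)$, and it
  moves points by $O(s)$.  By the chain rule,
  \begin{equation*}
    \phi^*\alpha=\Bigl(\Psi(s,\vartheta,\cdot)^*\alpha
    +\frac{2w}{s^2}\,d\psi\Bigr)\Bigr|_{\vartheta=2\psi/s^2}
    =\alpha+a\,d\psi+O(s)\;.\qedhere
  \end{equation*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: density}]
  Fix $t_0$.  Cover the compact set on which $\beta_t$ varies by
  finitely many open balls with compact closure in $O$.  We may assume
  that there are coordinates near each closed ball, none of whose
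  differentials is anywhere proportional to $\beta_{t_0}$.  For $t,t'$
  near $t_0$, a partition of unity writes $\beta_{t'}-\beta_t$ as a
  finite sum of small terms $a\,d\psi$, where $\psi$ is one of these
  coordinates and $a$ has support in the corresponding ball.  If we
  add these terms to $\beta_t$ one by one, all partial sums stay close
  to $\beta_{t_0}$.

  By compactness of $[0,1]$ we obtain finitely many forms
  \begin{equation*}
    \gamma_0=\alpha\;,\qquad\gamma_i=\gamma_{i-1}+a_i\,d\psi_i\;,
    \qquad\gamma_k=\beta_1\;,
  \end{equation*}
  where $a_i$ has compact support in a ball~$B_i$, and
  $\gamma_{i-1}\wedge d\psi_i$ vanishes nowhere on the closure of
  $B_i$.  Decrease $\epsilon$ until this last property holds for all
  forms within $\epsilon$ of $\gamma_{i-1}$.

  Starting from $\alpha_0=\alpha$, Lemma~\ref{lemma: twist} now gives
  successively diffeomorphisms~$\phi^{(i)}$, each reached by an
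  isotopy of displacement less than $\epsilon/k$, such that the
  contact forms $\alpha_i=(\phi^{(i)})^*\alpha_{i-1}$ satisfy
  $\abs{\alpha_i-\gamma_i}<i\epsilon/k$.  The composition
  $\phi^{(1)}\circ\dotsb\circ\phi^{(k)}$ has the required properties.
\end{proof}

\section{Overtwisted forms are dense in the Sobolev norms}
\label{sec: sobolev}

\begin{proof}[Proof of Theorem~\ref{thm: sobolev}]
  Multiplication by a smooth positive function is continuous in
  $W^{1,p}$.  We may therefore assume that
  $\alpha=dz-y\cdot dx$ in a chart containing the set
  $\{\abs x,\abs y,\abs z\le2\}$, where $x,y\in\RR^n$.  Let $W$ be the
  interior of $\{\abs x,\abs y,\abs z\le1\}$.

  By \cite[Theorem~1.1]{BEM}, an almost contact structure that is
  genuine near a closed set is homotopic, relative to this set, to a
  contact structure.  Deform the almost contact structure of $\alpha$
  inside $W$ so that it contains the germ of an overtwisted disk, and
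  apply this theorem.  We obtain an overtwisted contact
  form~$\alpha'$ that is homotopic to $\alpha$ through nowhere
  vanishing forms, by a homotopy with compact support in $W$.

  By Theorem~\ref{thm: density} we may assume that $\alpha'(\p_z)>0$
  on $W$.  After dividing by this function,
  \begin{equation*}
    \alpha'=\alpha+a(x,y,z)\cdot dx+b(x,y,z)\cdot dy\;,
  \end{equation*}
  where $a$ and $b$ have compact support in $W$.

  Let $0<\delta<\rho<1$.  Pull $\alpha'$ back by
  $(x,y,z)\mapsto(x,y/\delta,z/\delta)$ and multiply it by $\delta$.
  This gives an overtwisted form~$\alpha_\delta$ that agrees with
  $\alpha$ outside $\{\abs x<1,\ \abs y<\delta,\ \abs z<\delta\}$.
  Choose a non-increasing smooth function~$\chi$ that equals $1$ on
  $[0,1]$ and $0$ on $[3/2,\infty)$, and put
  \begin{equation*}
    g=1-(1-\delta/\rho)\;\chi(\abs x)\,\chi(\abs y/\rho)\,
    \chi(\abs z/\rho)\;.
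  \end{equation*}
  The function~$g$ is positive and non-decreasing in $\abs y$.  Hence
  $G(x,y,z)=(x,g\,y,z)$ is a compactly supported diffeomorphism, and
  \begin{equation*}
    G^*\alpha_\delta-\alpha=(1-g)\,y\cdot dx
    +\delta\,a\Bigl(x,\frac y\rho,\frac z\delta\Bigr)\cdot dx
    +\frac\delta\rho\,b\Bigl(x,\frac y\rho,\frac z\delta\Bigr)\cdot dy\;.
  \end{equation*}

  The first term has $C^1$-norm bounded independently of $\rho$ and
  $\delta$, and its support has volume $O(\rho^{n+1})$.  For fixed
  $\rho$, the other two terms have $C^1$-norm bounded independently of
  $\delta$, and their support has volume $O(\delta)$.  Given
  $p<\infty$, we choose first $\rho$ and then $\delta$ small, and the
  $W^{1,p}$-norm of the difference becomes as small as we like.  A
  diagonal sequence converges for all $p$, and Morrey's inequality
  gives convergence in the Hölder norms.
\end{proof}

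\end{document}
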